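\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\B}{\{0,1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\viol}{\mathrm{viol}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sosdeg}{\textrm{sos-deg}}
\newcommand{\LL}{\mathcal{L}}

\title{On the hardness of finding sum-of-squares proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that short sum-of-squares proofs are NP-hard to find. The starting point is a degree lower bound. We give CNF formulas that resolution refutes in width $O(\log D)$, but for which squares of degree-$D$ polynomials cannot certify that every assignment violates at least $3/D$ clauses. Our method has three applications:
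(1) it is NP-hard to distinguish formulas with polynomial-size resolution refutations from formulas whose sum-of-squares refutations all have exponential size, so sum-of-squares is not automatable unless $\mathrm P=\mathrm{NP}$;
(2) sum-of-squares needs exponentially large coefficients to simulate resolution efficiently;
(3) some CNF formulas have sum-of-squares refutations of logarithmic degree with polynomially many terms, although every sum-of-squares refutation of them takes exponentially many bits to write down.
\end{abstract}

\section{Introduction}

\subsection{Sum-of-squares proofs on the boolean hypercube}

Writing a function as a sum of squares (sos) proves that it is non-negative. For $f:\B^N\to\R_+$, let $\sosdeg(f)$ be the least $d$ such that $f$ is a sum of squares of polynomials of degree at most $d$. Lee, Prakash, de Wolf and Yuen~\cite{LPWY16} analyzed this measure for the functions $(|x|-k)(|x|-k-1)$. Their main tool was a theorem of Blekherman on symmetric sums of squares, and they asked what else that theorem can do in complexity theory and optimization.

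Much is now known about when small sos certificates fail to exist~\cite{Gri01,AH19}, and even about the limits of arbitrary semidefinite relaxations~\cite{LRS15,KL26}. The appeal of these certificates, however, comes from the expectation that a small one can be found when it does exist. We show that this expectation fails, already for CNF formulas.

A \emph{term} is a product of literals $x_i$ and $1-x_i$. For a clause $C$, let $V_C$ be the term that equals $1$ exactly when $C$ is violated. For a CNF formula $H$, put $\viol_H=\sum_{C\in H}V_C$. An \emph{sos refutation}, or Positivstellensatz refutation~\cite{GV01}, of $H$ is an identity on the hypercube
\begin{equation}\label{eq:ref}
-1=\sum_l p_l^2+\sum_{C\in H}g_C\,V_C ,
\end{equation}
where the $p_l$ and $g_C$ are given as real linear combinations of terms. Its \emph{size} is the number of terms used.\footnote{This is the usual size measure with twin variables. If only ordinary monomials are allowed, add for each variable $x$ a variable $x'$ and two clauses forcing $x'=1-x$, and replace each positive literal $x$ of $H$ by $\neg x'$. Our upper and lower bounds then carry over.} We write $\|p\|_1$ for the sum of the absolute values of the coefficients in the given representation of $p$. A resolution refutation can be converted into an sos refutation of polynomially related size and bit length~\cite{ALN16}.

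\subsection{Our result on sum-of-squares degree}

If $H$ is unsatisfiable then $\viol_H\ge1$. A narrow resolution refutation yields a low-degree certificate that $\viol_H\geq\eps$ for \emph{some} $\eps>0$~\cite{FGGR22}. We show that squares cannot always bring $\eps$ close to its true value.

\begin{theorem}\label{thm:gadget}
For every power of two $D\ge64$ there is a CNF formula $\Gamma_D$, constructible in time $D^{O(1)}$, such that
\begin{enumerate}
\item $\Gamma_D$ has a resolution refutation of length $D^{O(1)}$ and width $3\log_2D+13$;
\item $\sosdeg(\viol_{\Gamma_D}-\eps)>D$ whenever $2/D<\eps\le1$.
\end{enumerate}
\end{theorem}

The closest earlier results concern the weaker Sherali--Adams system, which uses non-negative combinations of terms in place of squares. They are due to Fleming, G\"o\"os, Grosser and Robere~\cite{FGGR22} and to G\"o\"os et al.~\cite{GHJ22}. Our formula is a variant of the sink-of-dag formulas of~\cite{GHJ22}, and the idea of adding extra paths and then merging them comes from that line of work.

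The new difficulty is that different terms of one square may inspect different parts of the dag. We show that a long chain of permutations nevertheless reveals to a low-degree square only that its two ends have equal Hamming weight. What remains is a symmetric rounding problem, which we settle with Blekherman's theorem and Markov's inequality. Similar arguments for symmetric problems appear in~\cite{LPWY16,Kur19}.

\subsection{Applications in complexity theory}

Throughout, $n$ is assumed to be sufficiently large.

\subsubsection{Automatability}

A proof system is \emph{automatable}~\cite{BPR00} if some algorithm refutes every unsatisfiable $H$ in time polynomial in $|H|$ plus the size of its shortest refutation. Atserias and M\"uller~\cite{AM20} proved that automating resolution is NP-hard. This was extended to cutting planes~\cite{GKMP20}, and to Nullstellensatz and polynomial calculus~\cite{dR21}. (The conference version of~\cite{dR21} also states the result for Sherali--Adams; we do not use this.) The case of sum-of-squares was left open in~\cite{dR21}, and to our knowledge has remained so. The following is our main theorem.

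\begin{theorem}\label{thm:main}
There is a polynomial-time algorithm that maps a $3$-CNF formula $F$ on $n$ variables to an unsatisfiable CNF formula $A(F)$ such that
\begin{enumerate}
\item if $F$ is satisfiable, then $A(F)$ has a resolution refutation of length $n^{O(1)}$;
\item if $F$ is unsatisfiable, then every sos refutation of $A(F)$ uses at least $(4/3)^n$ distinct terms, whatever its degree and coefficients.
\end{enumerate}
\end{theorem}

\begin{corollary}
Unless $\mathrm P=\mathrm{NP}$, sum-of-squares is not automatable. Neither is any system that polynomially simulates resolution and is polynomially simulated by sum-of-squares, such as Sherali--Adams. Moreover, for some $\gamma>0$ it is NP-hard to approximate the minimum sos refutation size of $H$ within a factor $2^{|H|^\gamma}$.
\end{corollary}

\begin{proof}
Run the automating algorithm on $A(F)$ for a suitable polynomial number of steps. It outputs a refutation if and only if $F$ is satisfiable. The last claim follows from $|A(F)|=n^{O(1)}$.
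\end{proof}

As in~\cite{AM20,dR21}, our formula asserts that a binary tree of $2^n$ assignments can be stored in polynomially many slots. This is a pigeonhole contradiction, and it is why a new idea is needed: sum-of-squares can count. We therefore place a copy of $\Gamma_D$ in every slot, and require a node to have children only for the violated clauses of its copy. Resolution can still follow any single branch of the tree. But by Theorem~\ref{thm:gadget}, low-degree squares are consistent with each node having only $O(1/D)$ children on average, and a tree that dies out so quickly fits in the slots.

\subsubsection{The coefficients needed to simulate resolution}

G\"o\"os et al.~\cite{GHJ22} showed that Sherali--Adams with coefficients written in unary cannot simulate resolution. Our construction gives the same separation for sum-of-squares.

\begin{theorem}\label{thm:unary}
There are CNF formulas of size $n^{O(1)}$, with resolution refutations of length $n^{O(1)}$, such that every sos refutation~\eqref{eq:ref} uses at least $(4/3)^n$ distinct terms or has $\sum_C\|g_C\|_1\ge2^n$.
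\end{theorem}

\subsubsection{Bit complexity of low-degree proofs}

A weaker hope is that a degree-$d$ refutation in $N$ variables can be found in time $N^{O(d)}$ by semidefinite programming. O'Donnell~\cite{OD17} pointed out that the coefficients may be too long to write down. Raghavendra and Weitz~\cite{RW17} and Hakoniemi~\cite{Hak21} showed that this happens for systems of polynomial equations in boolean variables. Those systems are not CNF formulas, and encoding their arithmetic by circuits exposes the integrality that the lower bounds need to keep hidden. Our chains provide an encoding that keeps it hidden.

\begin{theorem}\label{thm:bits}
There are CNF formulas of size $n^{O(1)}$ that have sos refutations of degree $O(\log n)$ and size $n^{O(1)}$, but for which every sos refutation with rational coefficients written in binary has bit length at least $(4/3)^n$.
\end{theorem}

\subsection{Organization}

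Section~\ref{sec:degree} proves Theorem~\ref{thm:gadget}. Section~\ref{sec:auto} proves Theorems~\ref{thm:main} and~\ref{thm:unary}, and Section~\ref{sec:bits} proves Theorem~\ref{thm:bits}. Two standard lemmas are proved in the appendices.

\section{Sum-of-squares degree of counting violated clauses}\label{sec:degree}

\subsection{Lower bound preliminaries}

Write $(z)_j=z(z-1)\cdots(z-j+1)$. For a polynomial $p$ on $\B^N$, let $\Sym(p)$ be the univariate polynomial defined by linearity from $\Sym(\prod_{i\in S}x_i)(z)=(z)_{|S|}/(N)_{|S|}$. At an integer $z\in[0,N]$ it equals the average of $p$ over the inputs of weight $z$.

We use Blekherman's theorem in the explicit form established in~\cite[Appendix~B]{LPWY16}. The linearity in the statement is obtained by decomposing each monomial as in that appendix and extending linearly.

\begin{theorem}[Blekherman; see \cite{LPWY16}]\label{thm:B}
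Let $d\le N/2$. Every polynomial $p$ of degree at most $d$ on $\B^N$ can be written as $p=\sum_{j+k\le d}|x|^kp_{j,k}$, where $p_{j,k}$ is homogeneous multilinear of degree $j$ and depends linearly on $p$, in such a way that
\[
\Sym(p^2)(z)=\sum_{j=0}^d w_j(z)\,\Big\|\sum_kz^kp_{j,k}\Big\|^2,
\qquad w_j(z)=\frac{(z)_j\,(N-z)_j}{(N)_{2j}} .
\]
Here $\|\cdot\|$ is the Euclidean norm of the coefficient vector.
\end{theorem}

\begin{fact}\label{fact:markov}
If a univariate $q$ has degree at most $d$ and $|q(t)|\le1$ for $t=1,\dots,R$, where $R\ge4d^2$, then $|q(0)|\le2$.
\end{fact}

\begin{proof}
Let $\beta=\max_{[0,R]}|q|$. Markov's inequality gives $|q'|\le2d^2\beta/R\le\beta/2$ on $[0,R]$. Every point of $[0,R]$ is within distance $1$ of $\{1,\dots,R\}$, so $\beta\le1+\beta/2$.
\end{proof}

\subsection{Chains of permutations}\label{sec:chains}

A \emph{chain} of length $L$ and width $m$ consists of vectors $a_1,\dots,a_L\in\B^m$ and permutations $\pi_1,\dots,\pi_{L-1}$ of $[m]$ with $a_{i+1}(\pi_i(r))=a_i(r)$ for all $i,r$. A \emph{chain variable} is either a bit $a_i(r)$ or a $\B$-valued function of a single $\pi_i$. We consider polynomials in chain variables and in further boolean variables $y$. For $u,v\in\B^m$ with $|u|=|v|$, let $\E_{u,v}$ denote expectation over a uniformly random chain with $a_1=u$ and $a_L=v$.

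Fix any $g<L$. Under $\E_{u,v}$ the permutations other than $\pi_g$ are independent and uniform, since each choice of them has exactly $|u|!\,(m-|u|)!$ completions. Once they are fixed, every bit of $a_1,\dots,a_g$ is a specific bit of $u$, and every bit of $a_{g+1},\dots,a_L$ is a specific bit of $v$.

A term of degree less than $L-1$ omits some $\pi_g$, so we can average it in this way. This maps each polynomial $p$ of degree less than $L-1$ to a polynomial $\Psi p$ in $(u,v,y)$ with
\begin{equation}\label{eq:psi}
\E_{u,v}[p]=\Psi p\ \text{ whenever }|u|=|v|,\qquad \deg\Psi p\le\deg p,\qquad\|\Psi p\|_1\le\|p\|_1 .
\end{equation}
If $p$ is written with ordinary monomials, then so is $\Psi p$.

Different terms omit different permutations, so it is not clear that averaging takes squares to low-degree sums of squares. The next lemma shows that it does.

\begin{lemma}\label{lem:chain}
Let $L=8D^2$ and $\deg p\le D$. There is a sum $\sigma$ of squares of polynomials of degree at most $D$ in $(u,v,y)$ such that $\E_{u,v}[p^2]=\sigma(u,v,y)$ whenever $|u|=|v|$. Moreover $\sigma\le(4L)^{2D}\|p\|_1^2$ on all boolean inputs.
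\end{lemma}

\begin{proof}
For $1<i<L$, a permutation $\tau$ of $[m]$ acts on chains by relabeling level $i$:
\[
\pi_{i-1}\mapsto\tau\pi_{i-1},\qquad a_i\mapsto a_i\circ\tau^{-1},\qquad\pi_i\mapsto\pi_i\tau^{-1}.
\]
Relabelings of different levels commute. They preserve the distribution defining $\E_{u,v}$, and they send chain variables to chain variables. Let $P_i$ be the average over all relabelings of level $i$. The $P_i$ are commuting orthogonal projections for each $\E_{u,v}$, and they increase neither the degree nor $\|\cdot\|_1$. For $T\subseteq\{2,\dots,L-1\}$ put
\[
p_T=\prod_{i\in T}(1-P_i)\prod_{i\notin T}P_i\;p .
\]
Then $\E_{u,v}[p^2]=\sum_T\E_{u,v}[p_T^2]$. Each chain variable is affected by at most two levels, so $p_T=0$ for $|T|>2D$.

Fix $T$ with $|T|\le2D$. Its complement in $\{2,\dots,L-1\}$ has at least $(2D+1)D$ elements and consists of at most $2D+1$ intervals. So there are $i<j$ with $j-i>D$ such that none of the levels $i+1,\dots,j-1$ is in $T$. Therefore $p_T=P\,p_T$, where $P=P_{i+1}\cdots P_{j-1}$. Call $\pi_i,\dots,\pi_{j-1}$ the \emph{inner} permutations, and let $\pi^{\rm out}$ be the list of all others.

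The operator $P$ averages over all factorizations of the product $\pi_{j-1}\cdots\pi_i$ into $j-i$ permutations. In a random factorization, all factors but any one are independent and uniform, whatever the product is. A term $h$ of $p_T$ has degree at most $D$, so it omits some inner $\pi_g$. Given $\pi^{\rm out}$ and the other inner permutations, $h$ is zero or a term of degree at most $D$ in $(u,v,y)$, as explained above. Hence $Ph$ is a polynomial of degree at most $D$ in $(u,v,y)$ whose coefficients depend only on $\pi^{\rm out}$. Summing over the terms, we get
\[
p_T=f_{T,\pi^{\rm out}}(u,v,y)\quad\text{on all chains},\qquad
\deg f_{T,\pi^{\rm out}}\le D,\qquad\|f_{T,\pi^{\rm out}}\|_1\le2^{2D}\|p\|_1 .
\]
Under every $\E_{u,v}$ the list $\pi^{\rm out}$ is uniform. So $\sigma=\sum_{|T|\le2D}\E_{\pi^{\rm out}}[f_{T,\pi^{\rm out}}^2]$ has the required form. The upper bound on $\sigma$ holds because there are at most $L^{2D}$ such sets $T$.
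\end{proof}

\subsection{Proof of Theorem~\ref{thm:gadget}}

Set
\[
L=8D^2,\qquad K=8D,\qquad R=64D^2,\qquad m=4KR=2^{11}D^3 .
\]
The variables of $\Gamma_D$ are bits $a_i(r)$ for $i\in[L]$ and $r\in[m]$, pointers $\pi_i(r)\in[m]$ written in binary for $i<L$, and bits $o_1,\dots,o_{m/K}$. The clauses are
\[
a_1(1),\qquad
a_i(r)\wedge[\pi_i(r)=r']\to a_{i+1}(r'),\qquad
a_L(r)\to o_{\lceil r/K\rceil},\qquad
\neg o_j .
\]
Resolution derives $\neg a_i(r)$ for $i=L,L-1,\dots,1$ in turn, resolving away the bits of $\pi_i(r)$ at each stage. This takes length $O(Lm^2)$ and width $\log_2m+2$, proving part~1.

For part~2, suppose that $\eps>0$ and that $\viol_{\Gamma_D}-\eps$ is a sum of squares of polynomials of degree at most $D$. We show that $\eps\le2/D$.

Take $x\in\B^{m-1}$ and $o\in\B^{m/K}$ with $|x|+1=K|o|$. Let $u=(1,x)$, and let $v$ be $o$ with each bit repeated $K$ times. On every chain from $u$ to $v$, the violated clauses are exactly the clauses $\neg o_j$ with $o_j=1$. By Lemma~\ref{lem:chain} there are polynomials $f_l$ of degree at most $D$ with
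\begin{equation}\label{eq:round}
|o|-\eps=\sum_lf_l(x,o)^2\qquad\text{whenever }|x|=K|o|-1 .
\end{equation}

Apply Theorem~\ref{thm:B} to each $f_l$ in the variables $x$, with $N=m-1$. By linearity, the components $(f_l)_{j,k}$ have coefficients that are polynomials of degree at most $D$ in $o$. Put $z=Kt-1$, sum the squared norms over $l$, and symmetrize over $o$ at weight $t$. This gives polynomials $q_j(t)$ of degree at most $4D-2j$. They are non-negative at the integers $t=0,1,\dots,R$, where they are averages of squares. By~\eqref{eq:round},
\begin{equation}\label{eq:uni}
t-\eps=\sum_{j=0}^Dw_j(Kt-1)\,q_j(t)
\end{equation}
for $t=1,\dots,R$. Both sides have degree at most $4D<R$, so~\eqref{eq:uni} is an identity of polynomials.

For $1\le t\le R$ and $0\le i<D$ we have $Kt-1-i\ge Kt/2$ and $m-Kt-i\ge m/2$. Hence
\[
w_j(Kt-1)\ge\frac{(Ktm/4)^j}{(N)_{2j}},\qquad\text{whereas}\qquad|w_j(-1)|\le\frac{j!\,m^j}{(N)_{2j}} .
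\]
For these $t$, each summand of~\eqref{eq:uni} is non-negative and therefore at most $t$. So for $j\ge1$,
\[
0\le|w_j(-1)|\,q_j(t)\le t\cdot j!\,(4/(Kt))^j\le j!\,(4/K)^j .
\]
Since $R=4(4D)^2$, Fact~\ref{fact:markov} gives $|w_j(-1)|\,q_j(0)\le2\,j!\,(4/K)^j$.

Now evaluate~\eqref{eq:uni} at $t=0$. The summand $j=0$ is $q_0(0)\ge0$, so
\[
\eps\le\sum_{j=1}^D2\,j!\,(4/K)^j\le\frac8K\sum_{j\ge1}(4D/K)^{j-1}=\frac{16}K=\frac2D .\tag*{$\square$}
\]

We will use the dual form of the theorem.

\begin{corollary}\label{cor:pe}
There is a linear functional $\pE$ on the functions of the variables of $\Gamma_D$ such that $\pE[1]=1$, $\pE[p^2]\ge0$ whenever $\deg p\le D$, and $\pE[\viol_{\Gamma_D}]\le3/D$.
\end{corollary}

\begin{proof}
The cone of sums of squares of polynomials of degree at most $D$ is closed: in the Fourier basis, the trace of a Gram matrix is the mean of the function it represents. The cone does not contain $\viol_{\Gamma_D}-3/D$, so some $\pE$ is non-negative on the cone and has $\pE[\viol_{\Gamma_D}]<(3/D)\pE[1]$. Each $V_C=V_C^2$ is in the cone, so $\pE[1]>0$, and we can normalize.
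\end{proof}

\section{Automating sum-of-squares}\label{sec:auto}

\subsection{The reduction}

Let $F$ be a $3$-CNF formula on $n$ variables. Repeat clauses so that their number is a power of two. Let $D$ be the least power of two with $D\ge n^3$. Let $\Gamma=\Gamma_D$ have $G$ clauses, with violation terms $V_1,\dots,V_G$ of degree at most $w=O(\log n)$. Put $\beta=12GD$, and let $M$ be the least power of two with $M\ge16n\beta$. All of these numbers are $n^{O(1)}$.

We first define a formula $B(F)$. Its \emph{slots} are the pairs $s=(i,r)$ with $0\le i\le n$ and $r\in[M]$; we call $i$ the level of $s$. Each slot has an activity bit $e_s$ and a label $\lambda_s\in\B^i$. A slot of level $i<n$ also has a copy $x_s$ of the variables of $\Gamma$, and pointers $\mathsf{next}_{s,c,b}\in[M]$ for $c\in[G]$ and $b\in\B$. A slot of level $n$ has a pointer $\mathsf{wit}_s$ to a clause of $F$. Finally there is a pointer $\mathsf{root}\in[M]$. All pointers are written in binary. The clauses are the following.
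\begin{itemize}
\item[(R)] If $\mathsf{root}=r$, then $e_{(0,r)}=1$.
\item[(S)] Let $s=(i,r)$ and $s'=(i+1,r')$. If $e_s=1$, $V_c(x_s)=1$ and $\mathsf{next}_{s,c,b}=r'$, then $e_{s'}=1$ and $\lambda_{s'}=(\lambda_s,b)$. The conclusion is imposed one bit at a time.
\item[(L)] If $s$ has level $n$, $e_s=1$ and $\mathsf{wit}_s$ points to a given clause of $F$, then each literal of that clause is false under $\lambda_s$.
\end{itemize}
There are $n^{O(1)}$ clauses, each of width $O(\log n)$. Since $\Gamma$ is unsatisfiable, (R) and (S) force all $2^n$ labels to occur at level $n$. As $M<2^n$, the formula is unsatisfiable.

We partition the variables into \emph{blocks}. For each slot, $(e_s,\lambda_s)$ is one block. Every other variable is a block by itself. A term or clause \emph{touches} a block if it contains one of its variables.

To pass from blocks to size we use a standard lifting step; see~\cite{AM20,dR21}. Given a CNF formula $H$ with blocks, the formula $H^*$ has for each block a selector bit and two copies of the block. For each clause $C$ of $H$, and each assignment $\theta$ to the selectors of the blocks that $C$ touches, $H^*$ has a clause $C^\theta$. It says that if the selectors agree with $\theta$, then $C$ holds on the selected copies.

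\begin{lemma}\label{lem:lift}
\begin{enumerate}
\item If $H$ has a resolution or sos refutation of size $S$ in which every clause and term touches at most $b$ blocks, then $H^*$ has a refutation of the same kind of size $2^{O(b)}S$. In the sos case the degree at most doubles.
\item If $H^*$ has an sos refutation with fewer than $(4/3)^n$ distinct terms, then $H$ has one in which every term of every $p_l$ and $g_C$ touches at most $n$ blocks. Neither $\sum_l\|p_l\|_1^2$ nor $\sum_C\|g_C\|_1$ increases.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:lift}. We set $A(F)=B(F)^*$. This formula is unsatisfiable and can be computed in polynomial time.

\subsection{Upper bound for satisfiable $F$}\label{sec:upper}

Let $a$ satisfy $F$. For a slot $s$ of level $i$, let $K_s$ be the clause $\neg e_s\vee\bigvee_{j\le i}[\lambda_{s,j}\ne a_j]$. We derive these clauses by downward induction on $i$.

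Let $i=n$. Each clause of $F$ has a literal that is true under $a$. So for each value $k$ of $\mathsf{wit}_s$, the clause $K_s\vee[\mathsf{wit}_s\ne k]$ is a weakening of a clause of type (L). Resolving away the bits of $\mathsf{wit}_s$ gives $K_s$.

Let $i<n$ and $b=a_{i+1}$. For each $c$ and $r'$, resolve the literals of $K_{(i+1,r')}$ one at a time against clauses of type (S). This gives
\[
K_s\vee[V_c(x_s)=0]\vee[\mathsf{next}_{s,c,b}\ne r'] .
\]
Resolving away the pointer gives $K_s\vee[V_c(x_s)=0]$ for every $c$. The refutation of $\Gamma$ now yields $K_s$.

Finally, the clauses $K_{(0,r)}=\neg e_{(0,r)}$ contradict (R). This refutation has length $n^{O(1)}$, and each of its clauses touches $O(\log n)$ blocks. Part~1 of Theorem~\ref{thm:main} follows from Lemma~\ref{lem:lift}.

\subsection{A tree that dies out}

For the lower bound, we first ignore the slots and work with a tree of exponential size. Its nodes are the sequences $\tau=((c_1,b_1),\dots,(c_i,b_i))$ with $0\le i\le n$, $c_j\in[G]$ and $b_j\in\B$. Such a node has level $i$ and label $(b_1,\dots,b_i)$. We write $\tau_j$ for its prefix of length $j$.

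Each node $\tau$ of level less than $n$ has its own copy $x^\tau$ of the variables of $\Gamma$, and $x$ denotes all these copies together. Define
\[
\alpha_\tau(x)=\prod_{j=1}^iV_{c_j}(x^{\tau_{j-1}}),\qquad\alpha_T=\prod_{\tau\in T}\alpha_\tau\quad\text{for a set $T$ of nodes}.
\]
We call $\tau$ \emph{active} if $\alpha_\tau=1$. Note that $\alpha_\tau$ is $\B$-valued and has degree at most $nw$.

From now on $\pE$ denotes the tensor product, over all copies, of the functional of Corollary~\ref{cor:pe}. Tensor products of positive semidefinite forms are positive semidefinite, so $\pE[p^2]\ge0$ whenever $\deg p\le D$. Put $\mu_c=\pE[V_c]\ge0$. Then $\sum_c\mu_c\le3/D$, and hence
\begin{equation}\label{eq:sub}
2(n+1)\sum_c\mu_c\le\frac12,\qquad\sum_{\tau\text{ of level }n}\pE[\alpha_\tau]=\Big(2\sum_c\mu_c\Big)^n\le2^{-n}.
\end{equation}
So the number of active nodes has small pseudo-expectation. We need it to stay small after reweighting by any low-degree square.

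\begin{lemma}\label{lem:tree}
If $\deg g\le D/2$, then $\sum_\tau\pE[\alpha_\tau g^2]\le\beta\,\pE[g^2]$.
\end{lemma}

\begin{proof}
On polynomials of degree at most $D/2$ in a single copy, consider the quadratic forms $Q(f)=\pE[f^2]$ and $Q_c(f)=\pE[V_cf^2]$. Both $V_c$ and $1-V_c$ are their own squares and have degree at most $D/2$, so $0\le Q_c\le Q$. Write $f=f_0+f_1$ with $f_0=\pE[f]$ constant. By Cauchy--Schwarz,
\[
Q_c(f)\le(n+1)Q_c(f_0)+(1+1/n)Q_c(f_1)\le(n+1)\mu_cf_0^2+(1+1/n)Q(f_1)=:Q'_c(f).
\]
Constants are orthogonal to mean-zero polynomials for both $Q$ and $Q'_c$.

Split $g=\sum_Sg_S$, where $g_S$ has mean zero in each copy indexed by $S$ and is constant in all other copies. Only sets with $|S|\le D/2$ occur, and $\pE[g^2]=\sum_S\pE[g_S^2]$. The form $\pE[\alpha_\tau g^2]$ is the tensor product of $Q_{c_j}$ at the nodes $\tau_{j-1}$ and of $Q$ elsewhere. Tensor products of positive semidefinite forms are monotone in each factor. Replacing each $Q_{c_j}$ by $Q'_{c_j}$ therefore gives
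\[
\pE[\alpha_\tau g^2]\le\sum_S\omega_S(\tau)\,\pE[g_S^2],\qquad
\omega_S(\tau)=\prod_{j=1}^i\begin{cases}1+1/n&\text{if }\tau_{j-1}\in S,\\(n+1)\mu_{c_j}&\text{otherwise.}\end{cases}
\]

Fix $S$. Group the nodes $\tau$ by their last proper ancestor in $S$ and the step taken from it, with one more group for the nodes that have no such ancestor. There are at most $1+2G|S|$ groups. Within a group, the factors up to and including that step have product at most $(1+1/n)^n<3$. By~\eqref{eq:sub}, the product of the remaining factors, summed over the group, is at most $\sum_{l\ge0}2^{-l}=2$. Hence $\sum_\tau\omega_S(\tau)\le6(1+GD)\le\beta$.
\end{proof}

\subsection{Packing the tree into the slots}

A \emph{placement} is a partial injection $\varphi$ from the nodes of the tree to $[M]$. For a placement $\psi$, let $y_\psi(\varphi)$ be the indicator that $\varphi$ extends $\psi$. In particular, $y_{\tau,r}$ indicates that $\varphi(\tau)=r$. The functions $y_\psi$ form a basis of the functions on placements, so we can define a linear functional $\Phi$ by
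\[
\Phi(y_\psi)=1/(M)_{|\psi|} .
\]
This is the probability that a uniformly random injection of the domain of $\psi$ equals $\psi$. It is the familiar Sherali--Adams functional for the pigeonhole principle. For every node $\tau$ and every $\psi$ with $|\psi|<M$, direct counting gives
\begin{equation}\label{eq:total}
\Phi\Big(y_\psi\cdot\Big(1-\sum_ry_{\tau,r}\Big)\Big)=0 .
\end{equation}

Each pair $(x,\varphi)$ defines an assignment $\xi(x,\varphi)$ to the variables of $B(F)$. Say that a node $\tau$ of level $i$ \emph{occupies} the slot $s=(i,r)$ if $\tau$ is active and $\varphi(\tau)=r$. At most one node occupies a slot. If none does, all variables of the slot are $0$. If $\tau$ does, we set them as follows.
\begin{itemize}
\item $e_s=1$, and $\lambda_s$ is the label of $\tau$.
\item If $i<n$, then $x_s=x^\tau$. If the child $\tau'=(\tau,(c,b))$ is active and placed, then $\mathsf{next}_{s,c,b}=\varphi(\tau')$. Otherwise all bits of this pointer are $0$.
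\item If $i=n$, then $\mathsf{wit}_s$ points to the first clause of $F$ violated by the label of $\tau$, or to the first clause if there is none.
\end{itemize}
The pointer $\mathsf{root}$ is the value of $\varphi$ at the root of the tree, or all zeros if the root is not placed. For a function $h$ of the variables of $B(F)$, define
\[
\LL(h)=\pE\big[\Phi(h\circ\xi)\big].
\]

Let $\mathcal S_k$ be the span of the functions $\alpha_T(x)\,g(x)\,y_\psi$, where $\psi$ has domain $T$, $|T|\le2k$ and $\deg g\le k$. Then $\mathcal S_k\mathcal S_l\subseteq\mathcal S_{k+l}$. Any function of a single block, composed with $\xi$, lies in $\mathcal S_1$:
\begin{itemize}
\item a function of $(e_s,\lambda_s)$, or a bit of $\mathsf{wit}_s$ or $\mathsf{root}$, is a linear combination of $1$ and the functions $\alpha_\tau y_{\tau,r}$;
\item a bit of $x_s$ has the form $\sum_\tau\alpha_\tau y_{\tau,r}x^\tau_j$;
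\item a bit of $\mathsf{next}_{s,c,b}$ is a sum of functions $\alpha_\tau\alpha_{\tau'}y_{\tau,r}y_{\tau',r'}$.
\end{itemize}
So if a term $h$ touches at most $k$ blocks, then $h\circ\xi\in\mathcal S_k$.

\begin{lemma}\label{lem:axioms}
We have $\LL(1)=1$, and $\LL(e_s)\le2^{-n}$ for slots of level $n$. If the term $h$ touches at most $n$ blocks, then $\LL(hV_C)=0$ for all clauses $C$ of types \textup{(R)} and \textup{(S)}. If $F$ is unsatisfiable, this also holds for type \textup{(L)}.
\end{lemma}

\begin{proof}
The first claim is clear, and the second follows from~\eqref{eq:sub}. If $F$ is unsatisfiable, then $\xi(x,\varphi)$ never violates a clause of type (L).

Let $C$ be a clause of type (S) for $s=(i,r)$, $c$ and $b$. If $\xi(x,\varphi)$ violates $C$, then some $\tau$ occupies $s$ and its child $\tau'=(\tau,(c,b))$ is active. If $\tau'$ were placed, it would occupy the slot named by $\mathsf{next}_{s,c,b}$ with the correct label, and $C$ would hold. So $\tau'$ is not placed, and
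\[
(hV_C)\circ\xi=\sum_{\tau\text{ of level }i}\alpha_\tau y_{\tau,r}\cdot\big((hV_C)\circ\xi\big)\cdot\Big(1-\sum_{r'}y_{\tau',r'}\Big).
\]
We have $(hV_C)\circ\xi\in\mathcal S_{2n}$ and $4n+1<M$. By~\eqref{eq:total}, $\Phi$ vanishes on every summand, for every $x$. Type (R) is handled in the same way, since such a clause can be violated only when the root is not placed.
\end{proof}

It remains to show that $\LL$ is non-negative on squares. The functional $\Phi$ alone is not, since sum-of-squares refutes the pigeonhole principle. We will use the fact that only active nodes are ever inspected.

Call $f:[M]^T\to\R$ \emph{harmonic} if it vanishes on non-injective maps, and its sum over any one coordinate is zero for every fixing of the others. Let $\E_{\rm inj}$ denote expectation over a uniformly random injection of the nodes involved into $[M]$. The next lemma is proved in Appendix~\ref{app:harm}.

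\begin{lemma}\label{lem:harm}
\begin{enumerate}
\item Every function $f$ on the injections $\varphi:T\to[M]$ can be written as $\sum_{U\subseteq T}f_U(\varphi|_U)$, where $f_U$ is harmonic and depends linearly on $f$.
\item Let $f$ and $f'$ be harmonic on $[M]^T$ and $[M]^{T'}$, with $|T\cup T'|\le M$. If $|T|\ne|T'|$, then $\E_{\rm inj}[ff']=0$. If $|T|=|T'|=k$ and $|T\setminus T'|=j$, then
\[
\E_{\rm inj}[ff']=\frac{(-1)^j}{(M)_{k+j}}\sum_\rho\sum_{\varphi\in[M]^T}f(\varphi)\,f'(\varphi\circ\rho),
\]
where $\rho$ ranges over the $j!$ bijections $T'\to T$ that fix $T\cap T'$ pointwise.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:psd}
If every term of $p$ touches at most $2n$ blocks, then $\LL(p^2)\ge0$.
\end{lemma}

\begin{proof}
Since $p\circ\xi\in\mathcal S_{2n}$, we can write $p\circ\xi=\sum_{|T|\le4n}\alpha_T\sum_{\psi}f_T(\psi)\,y_\psi$. Here $\psi$ ranges over the injections $T\to[M]$, and each value $f_T(\psi)$ is a polynomial in $x$ of degree at most $2n$. By the definition of $\Phi$,
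\begin{equation}\label{eq:gram}
\LL(p^2)=\sum_{T,T'}\pE\big[\alpha_{T\cup T'}\,\E_{\rm inj}[f_Tf_{T'}]\big].
\end{equation}
Decompose each $f_T$ by part~1 of Lemma~\ref{lem:harm}. Multiply its component on $U\subseteq T$ by $\alpha_{T\setminus U}$, and collect all components with the same $U$. This does not change the value of~\eqref{eq:gram}. So we may assume that every $f_T$ is harmonic, with values of degree at most $2n+4n^2w$ in $x$.

Below, these values are multiplied by at most $8n$ factors $\alpha_\tau$ before being squared. The resulting degree is at most $14n^2w\le D/2$, so both the positivity of $\pE$ and Lemma~\ref{lem:tree} apply.

Put $h_T=\sum_\varphi f_T(\varphi)^2$ and $m_T=\pE[\alpha_Th_T]\ge0$. The diagonal summand of~\eqref{eq:gram} for $T$ is $m_T/(M)_{|T|}$. Now let $T\ne T'$ with $|T|=|T'|=k$ and $|T\setminus T'|=j$; all other off-diagonal summands vanish. Since $\alpha_{T\cup T'}$ is its own square, part~2 of Lemma~\ref{lem:harm} and Cauchy--Schwarz give
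\[
\Big|\pE\big[\alpha_{T\cup T'}\E_{\rm inj}[f_Tf_{T'}]\big]\Big|\le\frac{j!}{(M)_{k+j}}\cdot\frac12\,\pE\big[\alpha_{T\cup T'}(h_T+h_{T'})\big].
\]
For fixed $T$ and $j$, the set $T'$ is determined by one of $\binom kj$ choices for $T\setminus T'$ together with the set $T'\setminus T$. Applying Lemma~\ref{lem:tree} $j$ times, we get
\[
j!\sum_{T'}\pE[\alpha_{T\cup T'}h_T]\le\binom kj\sum_{\tau^1,\dots,\tau^j}\pE[\alpha_{\tau^1}\cdots\alpha_{\tau^j}\,\alpha_Th_T]\le\binom kj\beta^jm_T .
\]
Also $(M)_{k+j}\ge(M)_k(M/2)^j$, because $k+j\le8n\le M/2$. By the symmetry between $T$ and $T'$,
\[
\LL(p^2)\ge\sum_T\frac{m_T}{(M)_{|T|}}\Big(1-\sum_{j\ge1}\binom{|T|}j(2\beta/M)^j\Big).
\]
The inner sum is at most $e^{8n\beta/M}-1\le e^{1/2}-1<1$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:unary}}

Suppose that $A(F)$ has an sos refutation with fewer than $(4/3)^n$ distinct terms. By Lemma~\ref{lem:lift}, $B(F)$ has a refutation~\eqref{eq:ref} in which all terms of the $p_l$ and $g_C$ touch at most $n$ blocks. Applying $\LL$ and using Lemmas~\ref{lem:axioms} and~\ref{lem:psd} gives
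\begin{equation}\label{eq:final}
-1\ge\sum_{C\text{ of type (L)}}\LL(g_CV_C).
\end{equation}
If $F$ is unsatisfiable, the right-hand side is $0$. This contradiction completes the proof of Theorem~\ref{thm:main}.

For Theorem~\ref{thm:unary}, take any satisfiable $F$. By Section~\ref{sec:upper}, $A(F)$ has a short resolution refutation. Let $C$ be a clause of type (L) for the slot $s$, and let $h$ be a term of $g_C$. Since $e_s$ is a factor of $V_C$, both $hV_C$ and $e_s-hV_C$ are $\B$-valued, and hence are their own squares. By Lemmas~\ref{lem:psd} and~\ref{lem:axioms}, $0\le\LL(hV_C)\le\LL(e_s)\le2^{-n}$. So~\eqref{eq:final} forces $\sum_C\|g_C\|_1\ge2^n$, and the original refutation of $A(F)$ obeys the same bound.\qed

\section{Bit complexity of low-degree refutations}\label{sec:bits}

We start from a system of the kind used by Hakoniemi~\cite{Hak21}, which combines the repeated squaring of~\cite{OD17,RW17} with the knapsack equations of Grigoriev~\cite{Gri01}. Let $N=4n$ and $k=n^2$. For $X_1,\dots,X_k\in\B^{2N}$ put $\kappa_i=|X_i|-N$, and consider the equations
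\begin{equation}\label{eq:sys}
2\kappa_1=1,\qquad\kappa_{i+1}=\kappa_i^2\quad(i<k),\qquad\kappa_k=0 .
\end{equation}
Let $\delta_1=1/2$ and $\delta_{i+1}=\delta_i^2$, so that $\delta_k=2^{-2^{k-1}}$.

\subsection{The formula and the upper bound}

Let $m$ be the least power of two with $m\ge6N^2$. Each equation of~\eqref{eq:sys} can be written as $|u(X)|=|v(X)|$, where $u(X),v(X)\in\B^m$ and every entry is a constant, a variable, or a product of two variables. For example, the middle equations read $|X_i|^2+N^2+N=|X_{i+1}|+2N|X_i|$.

For each equation, the formula $H$ has the variables of a chain of width $m$ and length $L=8n^2$. These are the bits $a_i(r)$ and binary pointers $\pi_i(r)$ and $\bar\pi_i(r)$. Its \emph{chain clauses} say that $\pi_i(r)=r'$ if and only if $\bar\pi_i(r')=r$, and that in this case $a_i(r)=a_{i+1}(r')$. Its \emph{end clauses} say, bit by bit, that $a_1=u(X)$ and $a_L=v(X)$. All clauses have width $O(\log n)$. The formula of Theorem~\ref{thm:bits} is $H^*$, with every variable in a block by itself.

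Modulo the chain clauses,
\[
|a_i|=\sum_{r,r'}[\pi_i(r)=r']\,a_i(r)=\sum_{r,r'}[\bar\pi_i(r')=r]\,a_{i+1}(r')=|a_{i+1}| .
\]
This derives the equations~\eqref{eq:sys} in degree $O(\log n)$ with $n^{O(1)}$ terms. Modulo those equations, $\kappa_1-\delta_1=0$ and
\[
\kappa_{i+1}-\delta_{i+1}=(\kappa_i-\delta_i)^2+2\delta_i(\kappa_i-\delta_i).
\]
By induction, $-\delta_k=\kappa_k-\delta_k$ is a non-negative combination of the squares $(\kappa_i-\delta_i)^2$. Dividing by $\delta_k$ refutes $H$. Part~1 of Lemma~\ref{lem:lift} gives the upper bound for $H^*$.

\subsection{The lower bound}

\begin{fact}\label{fact:div}
Let $h(u,v,y)$ have degree $d\le m$ and vanish whenever $|u|=|v|$. Then $h=(|u|-|v|)\,q$ for some $q$ of degree at most $d-1$.
\end{fact}

\begin{proof}
Treating each monomial in $y$ separately, we may assume that $h$ does not involve $y$. Put $x=(u,1-v)\in\B^{2m}$, so that $|x|-m=|u|-|v|$. In Theorem~\ref{thm:B} we have $\Sym(h^2)(m)=0$ and $w_j(m)>0$. Hence $\sum_lm^lh_{j,l}=0$ for every $j$, and so $h=\sum_{j,l}(|x|^l-m^l)\,h_{j,l}$.
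\end{proof}

Suppose that $H^*$ has a refutation of bit length $b<(4/3)^n$. By Lemma~\ref{lem:lift}, $H$ has a refutation in which all $p_l$ and $g_C$ have degree at most $n$, and
\[
\Lambda:=1+\sum_l\|p_l\|_1^2+\sum_C\|g_C\|_1\le2^{O(b)} .
\]

We eliminate the chains one at a time, beginning with the chain for $\kappa_k=0$. We keep the end vectors $(u^e,v^e)$ of each eliminated chain $e$ as variables, and maintain an identity
\begin{equation}\label{eq:inv}
-1=\sigma+\sum_{C\text{ remaining}}g_CV_C+\sum_{e\text{ eliminated}}(|u^e|-|v^e|)\,q_e .
\end{equation}
Here $\sigma$ is a sum of squares of polynomials of degree at most $n$, $\deg g_C\le n$, and $\deg q_e\le2n$.

To eliminate a chain, apply its $\E_{u,v}$ to~\eqref{eq:inv}, with $\bar\pi_i=\pi_i^{-1}$. Its chain clauses vanish. The other clauses, and the factors $|u^e|-|v^e|$, do not involve its interior variables. Replace $\sigma$ using Lemma~\ref{lem:chain} with $D=n$, and replace each multiplier by its image under $\Psi$. The resulting equation holds whenever $|u|=|v|$. The difference $h$ of its two sides has degree at most $2n+1$, so Fact~\ref{fact:div} restores the form~\eqref{eq:inv}.

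We bound the multiplier $q$ created by the first elimination. At that step, Lemma~\ref{lem:chain} and~\eqref{eq:psi} give $|h|\le(4L)^{2n}\Lambda$ pointwise. So the monomial coefficients of $h$ are at most $2^{O(n\log n)}\Lambda$ in absolute value. The equation $h=(|u|-|v|)q$ is a solvable linear system for the monomial coefficients of $q$. It has dimension $2^{O(n\log n)}$, and its matrix has integer entries bounded by $m$. By Cramer's rule we may choose $q$, written with ordinary monomials, so that
\[
\|q\|_1\le2^{2^{O(n\log n)}}\Lambda .
\]
By~\eqref{eq:psi}, later eliminations do not increase this norm.

When all chains are gone, substitute $u(X)$ and $v(X)$ for their end vectors. The end clauses vanish, the degrees at most double, and $\|q\|_1$ does not increase. We are left with an identity in $X$ that expresses $-1$ as a sum of squares of polynomials of degree at most $2n$, plus multiples of the equations~\eqref{eq:sys} with multipliers of degree at most $4n$.

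Apply to it the tensor product over $i$ of Grigoriev's functionals $p\mapsto\Sym(p)(N+\delta_i)$ on the variables $X_i$. By Theorem~\ref{thm:B}, this product is non-negative on the squares. Since $\Sym(|X_i|\,p)(z)=z\,\Sym(p)(z)$ for $\deg p<2N$, it treats each factor $\kappa_i$ as the number $\delta_i$. So all multiples of equations vanish, except that $\pm\kappa_kq$ contributes $\pm\delta_k$ times the value of $q$. Each monomial of degree at most $4n$ has value in $[0,1]$. Therefore $1\le\delta_k\|q\|_1$, that is,
\[
\log_2\Lambda\ge2^{n^2-1}-2^{O(n\log n)} .
\]
This contradicts $\Lambda\le2^{O(b)}$ and proves Theorem~\ref{thm:bits}.\qed

\section{Future work}

Several questions remain.
\begin{itemize}
\item Theorem~\ref{thm:main} gives a gap of $2^{|H|^\gamma}$ for a small constant $\gamma$. Low-degree search, combined with the size-degree trade-off of~\cite{AH19}, suggests that exponent $1/2$ in the number of variables is the natural limit for bounded-width formulas. Can hardness reach it?
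\item Does Theorem~\ref{thm:bits} hold with refutations of constant degree?
\item Our upper bounds use wide terms in $0/1$ variables. Is sum-of-squares also hard to automate when size counts monomials in $\pm1$ variables?
\item Theorem~\ref{thm:main} does not address \emph{weak} automatability, in which the algorithm may output a refutation in a stronger system. Can Lemma~\ref{lem:chain} say anything about that problem?
\end{itemize}

\appendix

\section{Proof of Lemma~\ref{lem:lift}}\label{app:lift}

\emph{Part 1.} For resolution, we derive $C^\theta$ for every clause $C$ of the refutation and every $\theta$. To simulate one step, consider each of the $2^{O(b)}$ assignments to the selectors of the blocks involved, and perform the step on the corresponding lifted premises. Then resolve away the selectors of the blocks that the conclusion does not touch.

For sum-of-squares, substitute $\zeta x^1+(1-\zeta)x^0$ for each variable $x$, where $\zeta$ is the selector of its block and $x^0,x^1$ are its copies. A term touching at most $b$ blocks becomes a sum of at most $2^b$ terms of at most twice the degree. Each $V_C$ becomes $\sum_\theta V_{C^\theta}$.

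\emph{Part 2.} Choose all selectors uniformly at random, and assign uniformly random values to the unselected copies. Under this restriction each $V_{C^\theta}$ becomes either $0$ or $V_C$, and each term becomes either $0$ or a term. So we obtain a refutation of $H$, and the two norms do not increase.

If a term contains a literal from a copy of some block, then that literal is set to $0$ with probability $1/4$. These events are independent for different blocks. So a term containing literals from copies of more than $n$ blocks survives with probability less than $(3/4)^n$. By the union bound, some restriction removes all such terms.\qed

\section{Proof of Lemma~\ref{lem:harm}}\label{app:harm}

\emph{Part 1.} We use induction on $|T|$; the case $T=\emptyset$ is trivial. Among the functions on injections $T\to[M]$, consider the span of those that ignore some coordinate. Subtract from $f$ its orthogonal projection onto this span. The remainder is orthogonal to every indicator that fixes all coordinates but one, so its extension by zero to $[M]^T$ is harmonic. The projection is decomposed by induction. Making these choices on a basis gives linearity.

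\emph{Part 2.} Put $U=T\setminus T'$ and $U'=T'\setminus T$. Since $f$ and $f'$ vanish on non-injective maps,
\[
(M)_{|T\cup T'|}\,\E_{\rm inj}[ff']=\sum_{\varphi\in[M]^{T\cup T'}}f(\varphi|_T)\,f'(\varphi|_{T'})\prod_{\tau\in U,\ \tau'\in U'}\big(1-[\varphi(\tau)=\varphi(\tau')]\big).
\]
Expand the product as a sum over edge sets $E\subseteq U\times U'$, with sign $(-1)^{|E|}$. If two edges of $E$ share an endpoint, then $\varphi|_T$ or $\varphi|_{T'}$ is not injective, and the summand vanishes. If some element of $U\cup U'$ is not covered by $E$, then summing over its coordinate gives zero, by harmonicity. Only perfect matchings between $U$ and $U'$ remain. They exist only when $|T|=|T'|$, and then they give the stated formula.\qed

\end{document}
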